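\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[english]{babel}

\newtheorem{Atheorem}{Theorem}
\renewcommand{\theAtheorem}{\Alph{Atheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Free}{\mathbb F}
\newcommand{\Ball}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\bphi}{\bar\phi}
\newcommand{\bpsi}{\bar\psi}

\title[Quasi-isometries of wreath products]{Quasi-isometries of wreath products and the classification of lamplighter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that quasi-isometries between wreath products of finitely generated groups, with non-trivial lamps and infinite bases, coarsely preserve the projection to the base. The case of finite lamps over a two-ended base is due to Eskin, Fisher and Whyte, and we treat all the others. We classify up to quasi-isometry the wreath products with finite lamps, and those with infinite virtually abelian lamps, over arbitrary infinite finitely generated bases. Finally, we show that a group quasi-isometric to $\Z\wr\Z$ is virtually a cyclic extension of a locally virtually abelian group.
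\end{abstract}

\maketitle

\section*{Introduction}

The Baumslag-Solitar groups $BS(1,n)$ converge to $\Z\wr\Z$ in the space of marked groups \cite{Sta06}. Among the limits of Baumslag-Solitar groups which Guyot and Stalder classify up to isomorphism \cite{GS12}, this is the only solvable one, and it is a quotient of all the others. The large-scale geometry of Baumslag-Solitar groups is well understood \cite{FM98,Why01}. For $\Z\wr\Z$ it was not known, as far as we are aware, whether quasi-isometries respect the projection to $\Z$. We show that they do, by an argument which applies to general wreath products.

Throughout the paper $A,A'$ are non-trivial finitely generated groups and $B,B'$ are infinite finitely generated groups. The wreath product $A\wr B=A^{(B)}\rtimes B$ has \emph{lamp group} $A$ and \emph{base} $B$, and $\pi$ denotes its projection to $B$. We call it \emph{exceptional} if $A$ is finite and $B$ is virtually cyclic.

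Dyubina \cite{Dyu00} observed that bi-Lipschitz equivalent lamp groups give quasi-isometric wreath products. Rigidity is harder. Eskin, Fisher and Whyte \cite{EFW12,EFW13} settled the exceptional case by coarse differentiation. Genevois and Tessera \cite{GT24} settled the case of finite lamps over a finitely presented one-ended base. Bensaid, Genevois and Tessera \cite{BGT24} allowed certain infinite lamp groups, under a hypothesis which forbids small subspaces to coarsely separate the base. A recent account of the subject is \cite{Dum26}. These results do not cover $\Z\wr\Z$, lamplighters over non-abelian free groups, or lamplighters over general infinitely presented groups.

\paragraph{Results}
Our main theorem requires no hypothesis on growth, ends or presentations.

\begin{Atheorem}[Th. \ref{ThBase} and Pr. \ref{PropOneEnd}] \label{ThmA}
Assume that $A\wr B$ is not exceptional. For every quasi-isometry $\phi:A\wr B\to A'\wr B'$ there is a quasi-isometry $\bphi:B\to B'$ such that $\pi\circ\phi$ is at bounded distance from $\bphi\circ\pi$.

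If $B$ is one-ended, then $\phi$ is at bounded distance from $(c,b)\mapsto(\alpha(c),\bphi(b))$ for some bijection $\alpha:A^{(B)}\to A'^{(B')}$.
\end{Atheorem}

Being exceptional is a quasi-isometry invariant of wreath products (Pr. \ref{PropSublin}). Hence \emph{quasi-isometric wreath products always have quasi-isometric bases}.

Write $[r]=\{1,\dots,r\}$. We say that a quasi-isometry $f:B\to B'$ has \emph{type} $(r,s)$ if some bijection $B\times[r]\to B'\times[s]$ covers $f$ up to a bounded error. These are the quasi-$(s/r)$-to-one maps of \cite{GT24}. We complete the classification of lamplighter groups.

\begin{Atheorem}[Th. \ref{ThFinite}] \label{ThmB}
Let $F,F'$ be finite groups of orders $m,n\ge2$.
\begin{itemize}
\item If $B$ is not amenable, then $F\wr B$ and $F'\wr B'$ are quasi-isometric if and only if $B$ and $B'$ are quasi-isometric and $m,n$ have the same prime divisors.
\item If $B$ is amenable, then $F\wr B$ and $F'\wr B'$ are quasi-isometric if and only if $m=q^r$ and $n=q^s$ for some positive integers $q,r,s$ such that there is a quasi-isometry $B\to B'$ of type $(r,s)$.
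\end{itemize}
\end{Atheorem}

This is the criterion of \cite{GT24}, with both of its hypotheses on the bases removed. For example, $(\Z/2\Z)\wr\Free_2$ and $(\Z/3\Z)\wr\Free_2$ are not quasi-isometric. For infinite lamps we obtain:

\begin{Atheorem}[Th. \ref{ThAbelian}] \label{ThmC}
Let $d\ge1$. Then $A\wr B$ is quasi-isometric to $\Z^d\wr B'$ if and only if $A$ is virtually $\Z^e$ for some $e\ge1$ and there is a quasi-isometry $B\to B'$ of type $(e,d)$.
\end{Atheorem}

Our last result returns to the limit of the groups $BS(1,n)$. A group has \emph{unique roots} if $x^k=y^k$ with $k\neq0$ implies $x=y$. This holds in every bi-orderable group.

\begin{Atheorem}[Th. \ref{ThRigid}] \label{ThmD}
A finitely generated group $\Gamma$ quasi-isometric to $\Z\wr\Z$ has a subgroup $N\rtimes\Z$ of index at most two in which $N$ is locally virtually abelian. In particular $\Gamma$ is elementary amenable. If $\Gamma$ has unique roots, then it is commensurable with $\Z\wr\Z$.
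\end{Atheorem}

One cannot conclude in general that $\Gamma$ is virtually solvable, as $(\Z\times A_5)\wr\Z$ shows \cite{Dyu00}.

The proof of Theorem \ref{ThmA} has two steps. In Section \ref{SecPlanes} we show that a topological plane in an asymptotic cone of a wreath product lies either in a fibre of $\pi$ or in a copy of the cone of the base. This is a topological counterpart of the embedding theorem of \cite{GT24}, and it yields Theorem \ref{ThmA} up to a sublinear error. In Section \ref{SecBase} we make the error bounded. To do so we mark the position of a site by a large change of lamps around it, and we use the fact that such a mark cannot be moved from a distance.

\section{Backgrounds} \label{SecBack}

\subsection{Wreath products}
A finitely generated group is identified with the vertex set of a Cayley graph. A subset is \emph{connected} if it spans a connected subgraph. We write $\Ball(b,r)$ for a closed ball and $S^{+r}$ for the closed $r$-neighbourhood of a set $S$.

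An element of $W=A\wr B$ is a pair $x=(c,b)$. Its \emph{configuration} $c:B\to A$ is finitely supported and $b=\pi(x)$ is its \emph{cursor}. Points of $B$ are called \emph{sites}, and we identify $c$ with $(c,1)$. We generate $W$ by the generators of $A$ and $B$. Thus an edge either moves the cursor along an edge of $B$, or moves the lamp $c(b)$ along an edge of $A$. The map $\pi$ is $1$-Lipschitz, and it is isometric on each set $\{c\}\times B$. The following facts are immediate.
\begin{itemize}
\item[(W1)] A path does not change the lamps at sites which its cursor does not visit. In particular the configurations of $x$ and $y$ agree off $\Ball(\pi x,d(x,y))$.
\item[(W2)] If $D\subset B$ is connected, $b,b'\in D$ and $c,c'$ agree off $D$, then some path from $(c,b)$ to $(c',b')$ keeps its cursor in $D$.
\item[(W3)] For $Z\subset B$, the map $\rho_Z:W\to W$ which resets the lamps outside $Z$ to $1$ is $1$-Lipschitz. Hence $d_Z(x,y)=d(\rho_Zx,\rho_Zy)$ is a pseudo-metric and $d_Z\le d$. We have $d_Z(x,y)=d(\pi x,\pi y)$ if the configurations agree on $Z$, and $d_Z(x,y)=d(x,y)$ if they agree off $Z$.
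\end{itemize}

The next lemma is the reason for setting the exceptional groups aside.

\begin{lemma} \label{LemLong}
Assume that $W$ is not exceptional. For every integer $M$ and every large enough integer $r$, there is a geodesic $\sigma:\{-Mr,\dots,Mr\}\to W$ with $\sigma(0)=1$ whose cursor stays in $\Ball(1,r)$.
\end{lemma}

\begin{proof}
If $A$ is infinite, take a geodesic of $A$. Otherwise $B$ is not virtually cyclic, so $|\Ball(1,r)|/r$ tends to infinity \cite{WD84}. Let $r'=\lfloor r/4\rfloor$ and let $c$ have support $\Ball(1,r')$. A geodesic from $1$ to $c$ has length at least $|\Ball(1,r')|$. It changes no lamp outside this ball, and between two lamp moves its cursor follows a geodesic. So the cursor stays in $\Ball(1,2r')$. It remains to translate the midpoint to $1$.
\end{proof}

\subsection{Quasi-isometries}
We write $W'=A'\wr B'$. For an integer $L\ge1$, an \emph{$L$-quasi-isometry} is an $L$-Lipschitz map $\phi:W\to W'$ given with an $L$-Lipschitz map $\psi:W'\to W$ such that $\psi\phi$ and $\phi\psi$ move points by at most $L$. Every quasi-isometry is of this form for some $L$. We always set
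$$h=\pi\circ\phi:W\longrightarrow B'.$$
From (W1) we get:
\begin{itemize}
\item[(W4)] If $x_0,\dots,x_N$ is a path in $W$, then the configurations of $\phi(x_0)$ and $\phi(x_N)$ agree off $\{h(x_0),\dots,h(x_N)\}^{+L}$.
\end{itemize}

\subsection{Asymptotic cones} \label{SubSecCones}
We refer to \cite{DK18} for this notion. Fix a non-principal ultrafilter $\omega$, scaling factors $\lambda_n\to\infty$ and base points $o_n\in W$. A sequence $(x_n)$ is \emph{admissible} if $d(x_n,o_n)=O(\lambda_n)$. It then defines a point $[x_n]$ of the asymptotic cone $X$ of $W$. Let $Y$ be the cone of $B$ based at $(\pi o_n)$, and let $\pi:X\to Y$ be the induced map. A \emph{fibre} of $X$ is a fibre of $\pi$. A \emph{leaf} of $X$ is a non-empty set of the form $\{[(\xi_n,b_n)]\}$, where the configurations $\xi_n$ are fixed and the cursors $b_n$ vary. The map $\pi$ is isometric on each leaf.

For $x=[(c_n,b_n)]$ and $y=[(c'_n,b'_n)]$, let $\Delta(x,y)\subset Y$ be the ultralimit of the sets
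$$\{z\in B: c_n(z)\neq c'_n(z)\}\cup\{b_n,b'_n\}.$$
By (W1), this closed set does not depend on the representatives and lies within distance $d(x,y)$ of $\pi x$. Moreover $\Delta(x,z)\subset\Delta(x,y)\cup\Delta(y,z)$. Any two points of a connected set are joined in it by finite chains with arbitrarily small steps. Therefore
\begin{equation} \label{EqDelta}
\Delta(x,y)\subset\overline{\pi(E)}\quad\text{whenever $x,y$ lie in a connected set } E\subset X.
\end{equation}

\section{Planes in asymptotic cones} \label{SecPlanes}

In this section we locate the topological planes of $X$, and we deduce a sublinear form of Theorem \ref{ThmA}.

\begin{theorem} \label{ThPlanes}
The image of a continuous injective map $f:\R^2\to X$ lies in a fibre or in a leaf.
\end{theorem}

The proof relies on the following estimate.

\begin{lemma} \label{LemCore}
Let $x,y,x',y'\in X$ and $\beta\in Y$. If $\Delta(x,y)=\{\beta\}$ and $\beta\notin\Delta(x',y')$, then
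$$d(x,y)\le 2d(x,x')+2d(y,y').$$
\end{lemma}

\begin{proof}
Write $\beta=[\beta_n]$, pick $0<r<d(\beta,\Delta(x',y'))$ and set $Z_n=\Ball(\beta_n,r\lambda_n)$. For $\omega$-almost every $n$, the configurations of $x_n,y_n$ agree off $Z_n$ and those of $x'_n,y'_n$ agree on $Z_n$. By (W3) and the triangle inequality for $d_{Z_n}$,
$$d(x_n,y_n)\le d(x_n,x'_n)+d(\pi x'_n,\pi y'_n)+d(y'_n,y_n).$$
Since $\pi x=\pi y=\beta$, we also have $d(\pi x',\pi y')\le d(x,x')+d(y,y')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThPlanes}]
Assume that $H=\pi\circ f$ is not constant. We first show that, for every $\beta\in Y$, \emph{the open set $\R^2\setminus H^{-1}(\beta)$ is connected and dense}.

Let $U$ be one of its components, so that $\partial U\subset H^{-1}(\beta)$. Let $p,q$ lie in a connected subset of $\partial U$. By \eqref{EqDelta} we have $\Delta(fp,fq)=\{\beta\}$. Any $p',q'\in U$ are joined by an arc in $U$, so $\beta\notin\Delta(fp',fq')$, again by \eqref{EqDelta}. We apply Lemma \ref{LemCore} and let $p'\to p$ and $q'\to q$. This gives $fp=fq$, hence $p=q$. Thus $\partial U$ is a closed totally disconnected subset of the plane. Such a set has dimension at most zero, and its complement is connected and dense \cite[Ch. II and IV]{HW41}. As $U$ is open and closed in this complement, $U=\R^2\setminus\partial U$. This proves the claim.

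Now let $p,q\in\R^2$ be arbitrary. If $\beta\notin\{Hp,Hq\}$, some arc from $p$ to $q$ avoids $H^{-1}(\beta)$. Hence
\begin{equation} \label{EqTwo}
\Delta(fp,fq)=\{Hp,Hq\}.
\end{equation}
Write $f(z)=[(c^z_n,b^z_n)]$. Fix $p,q$ with $Hp\ne Hq$, and let $Z_n$ be the ball of centre $b_n^p$ and radius $\frac12d(Hp,Hq)\lambda_n$. Let $\xi_n$ be equal to $c_n^q$ on $Z_n$ and to $c_n^p$ off $Z_n$. The sequences $(\xi_n,b_n^z)$ are admissible by (W3), and the points $g(z)=[(\xi_n,b^z_n)]$ lie in a single leaf.

Consider sites $w_n$ at which $c^z_n$ and $\xi_n$ differ. If $w_n\in Z_n$ for $\omega$-almost every $n$, then $[w_n]$ lies in $\Delta(fz,fq)$ and is not $Hq$. Otherwise $[w_n]$ lies in $\Delta(fz,fp)$ and is not $Hp$. By \eqref{EqTwo}, we get $\Delta(fz,gz)=\{Hz\}$ for every $z$. So whenever $Hz'\neq Hz$, Lemma \ref{LemCore} yields
$$d(fz,gz)\le 2d(fz,fz')+2d(Hz,Hz').$$
Such points $z'$ are dense, and therefore $f=g$.
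\end{proof}

Call a subset of $X$ \emph{vertical} if it is connected and contained in a fibre, and \emph{horizontal} if it is contained in a leaf. A set with more than one point cannot be both.

\begin{lemma} \label{LemParallel}
Let each of $E,E'\subset X$ be vertical or horizontal. Assume that an unbounded subset of $E$ lies in a bounded neighbourhood of $E'$. Then either both sets are vertical and lie in the same fibre, or both are horizontal and any leaves containing them coincide.
\end{lemma}

\begin{proof}
There are a constant $D$ and points $x,y\in E$, $x',y'\in E'$ with $d(x,x')\le D$, $d(y,y')\le D$ and $d(x,y)>4D+2$.

Suppose that $E$ is vertical. Then $d(\pi x',\pi y')\le2D<d(x',y')$, so $E'$ is not horizontal. If it were in another fibre, \eqref{EqDelta} and Lemma \ref{LemCore} would give $d(x,y)\le4D$.

Suppose that $E$ is horizontal. Then $d(\pi x',\pi y')>0$, so $E'$ is horizontal too. Let $(\xi_n)$ and $(\xi'_n)$ define leaves containing $E$ and $E'$. By (W1), for $\omega$-almost every $n$, these configurations agree off each of the balls of radius $(D+1)\lambda_n$ around $\pi x_n$ and $\pi y_n$. The two balls are disjoint, so $\xi_n=\xi'_n$.
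\end{proof}

\begin{proposition} \label{PropSublin}
Assume that $W$ is not exceptional and is quasi-isometric to $W'$. Then $W'$ is not exceptional. For every $L$ and every $\eps>0$ there is $C$ such that every $L$-quasi-isometry $\phi:W\to W'$ satisfies
\begin{equation} \label{EqSublin}
d(hx,hy)\le L\,d(\pi x,\pi y)+\eps\, d(x,y)+C\qquad\text{for all }x,y\in W.
\end{equation}
\end{proposition}

\begin{proof}
Let $(\phi_n)$ be a sequence of $L$-quasi-isometries. It induces a bi-Lipschitz homeomorphism $\phi_\omega:X\to X'$, where $X'$ is the cone of $W'$ based at $(\phi_no_n)$. We show that $\phi_\omega$ sends fibres into fibres.

\emph{Planes in the fibres.}
By Lemma \ref{LemLong}, applied with $M$ tending slowly to infinity, there are integers $r_n=o(\lambda_n)$ and geodesics $\sigma_n$ with the following properties. They satisfy $\sigma_n(0)=1$, their cursors stay in $\Ball(1,r_n)$, and they are defined on intervals $[-\ell_n,\ell_n]$ with $\ell_n/\lambda_n\to\infty$. For $s\in\R$, let $u_n(s)$ be the configuration of $\sigma_n(\lfloor s\lambda_n\rfloor)$. It is supported in $\Ball(1,r_n)$. Let $v_n(s)$ be its conjugate by a fixed element of $B$ of length $2r_n+1$, so that $v_n(s)$ is supported off $\Ball(1,r_n)$. For an admissible sequence $\mathbf x=(x_n)$ we set
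$$P_{\mathbf x}(s,t)=[x_nu_n(s)v_n(t)].$$
This map takes its values in the fibre of $[x_n]=P_{\mathbf x}(0,0)$. By (W3),
$$\max(|s-s'|,|t-t'|)\le d\big(P_{\mathbf x}(s,t),P_{\mathbf x}(s',t')\big)\le|s-s'|+|t-t'|.$$
By Theorem \ref{ThPlanes}, the set $E_{\mathbf x}=\phi_\omega(P_{\mathbf x}(\R^2))$ is vertical or horizontal.

\emph{Comparing two planes.}
Let $\mathbf x,\mathbf y$ be admissible sequences with $\pi x_n=\pi y_n$. Write $y_n=x_nk'_nk''_n$, where the configuration $k'_n$ is supported off $\Ball(1,r_n)$ and $k''_n$ is supported in it. Both have length $O(\lambda_n)$ by (W3). Put $z_n=x_nk'_n$. As $k'_n$ commutes with $u_n(s)$, the distance from $P_{\mathbf x}(s,0)$ to $P_{\mathbf z}(s,0)$ is independent of $s$. As $k''_n$ commutes with $v_n(t)$, the distance from $P_{\mathbf z}(0,t)$ to $P_{\mathbf y}(0,t)$ is independent of $t$. Applying Lemma \ref{LemParallel} twice, we obtain the following alternative for a given sequence of cursors $(b_n)$. Either the sets $E_{\mathbf x}$ with $\pi x_n=b_n$ all lie in one fibre, or they all lie in one leaf $\Lambda$.

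\emph{The second case does not occur.}
In that case $\phi_\omega$ sends every point $[(c_n,b_n)]$ into $\Lambda$. Let $\mathbf y$ be any admissible sequence. Moving the cursor to $b_n$ displaces the points of $P_{\mathbf y}(\R^2)$ by a bounded amount. So $E_{\mathbf y}$ lies in a bounded neighbourhood of $\Lambda$, and hence in $\Lambda$ by Lemma \ref{LemParallel}. As $\phi_\omega$ is onto, we get $X'=\Lambda$. This is absurd, because changing a lamp at distance $\lfloor\lambda_n\rfloor$ from the cursor produces two distinct points in one fibre of $X'$.

Thus fibres go into fibres, and $X'$ contains a vertical plane. If $W'$ were exceptional, a ball of radius $r$ in $B'$ could be toured, and all its lamps changed at will, in $O(r+1)$ steps. Then $\Delta(x,y)=\{\beta\}$ would force $x=y$, and vertical sets would be points by \eqref{EqDelta}. So $W'$ is not exceptional.

It suffices to prove \eqref{EqSublin} when $\pi x=\pi y$, since moving the cursor of $y$ to $\pi x$ at most doubles $d(x,y)$. If this failed, there would be $\phi_n,x_n,y_n$ with $\pi x_n=\pi y_n$ and $d(\pi\phi_nx_n,\pi\phi_ny_n)>\eps d(x_n,y_n)+n$. Taking $o_n=x_n$ and $\lambda_n=d(x_n,y_n)$, we would find two points of one fibre with images in distinct fibres.
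\end{proof}

\section{Quasi-isometries preserve the base} \label{SecBase}

In this section $W$ and $W'$ are not exceptional and $\phi:W\to W'$ is an $L$-quasi-isometry. Constants depend on $L$ and on the two Cayley graphs, but not on $\phi$. We set $\bphi(b)=h(1,b)$, and we define $\bpsi$ likewise.

\begin{theorem} \label{ThBase}
There is a constant $R$ such that $d(h(x),\bphi(\pi x))\le R$ for every $x\in W$. The maps $\bphi$ and $\bpsi$ are $L$-Lipschitz and quasi-inverse to each other, with uniform constants.
\end{theorem}

We put $\eta=1/(20L)$. The first lemma says that $h$ does not contract the sets $\{c\}\times B$ too much. The second one provides the marks.

\begin{lemma} \label{LemLeaf}
If $d(b,b')$ is large enough, then $d(h(c,b),h(c,b'))\ge 10\eta\,d(b,b')$ for every configuration $c$.
\end{lemma}

\begin{proof}
Apply \eqref{EqSublin} to $\psi$ and the points $\phi(c,b),\phi(c,b')$, with $\eps=1/(4L)$. This gives
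$$d(b,b')-2L\le L\,d(h(c,b),h(c,b'))+\tfrac14d(b,b')+C.\qedhere$$
\end{proof}

\begin{lemma} \label{LemMark}
For every large enough integer $t$ and every site $p$, there is a configuration $k$ supported in $\Ball(p,t-1)$ such that the following hold for every configuration $c$:
\begin{itemize}
\item[$(i)$] $d(\phi(c,p),\phi(ck,p))\ge 9Lt$;
\item[$(ii)$] the ball $\Ball(h(c,p),\eta t)$ contains $h(ck,p)$ and all the sites at which the configurations of $\phi(c,p)$ and $\phi(ck,p)$ differ.
\end{itemize}
\end{lemma}

\begin{proof}
Let $r=\lfloor\eta t/4L\rfloor$. By Lemma \ref{LemLong}, there is a geodesic of length $10L^2t$ which starts at $1$ and whose cursor stays in $\Ball(1,r)$. Bringing the cursor back to $1$, we extend it to a path of length at most $11L^2t$. This path ends at a configuration $u$ of length at least $10L^2t-r$. Let $k=pup^{-1}$, so that $(c,p)u=(ck,p)$. The distance in $(i)$ is at least $(10L^2t-r-2L)/L$, which exceeds $9Lt$ for large $t$.

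Translate the path so that it starts at $(c,p)$. By \eqref{EqSublin} with $\eps=\eta/(44L^2)$, each of its points $x$ satisfies
$$d(h(x),h(c,p))\le Lr+\eta t/4+C\le\eta t-L$$
for large $t$. Now $(ii)$ follows from (W4).
\end{proof}

Fix an integer $t_0$ with $\eta t_0\ge3L$, beyond which both lemmas apply. The next lemma improves a bound on the displacement of a site $p$ while the cursor works far from $p$.

\begin{lemma} \label{LemImprove}
Let $x_i=(c_i,b_i)$, $0\le i\le N$, be a path in $W$ with $b_0=b_N=b$. Let $p$ be a site with $d(p,b)=t\ge t_0$ and $d(p,b_i)\ge t$ for all $i$. If
$$d(h(c_i,p),h(c_0,p))\le3\eta t\quad\text{for all }i,$$
then $d(h(c_N,p),h(c_0,p))\le2\eta t$.
\end{lemma}

\begin{proof}
Let $k$ be given by Lemma \ref{LemMark} and set $Z=\Ball(h(c_0,p),\eta t)$. The cursors $b_i$ avoid the support of $k$, so the points $x_i^*=(c_ik,b_i)$ also form a path.

The sites $h(c_i,p)$ and $h(c_ik,p)$ lie within $4\eta t$ of the centre of $Z$. By Lemma \ref{LemLeaf}, they are at distance at least $10\eta t$ from $h(x_i)$ and $h(x_i^*)$ respectively. Hence $h(x_i)$ and $h(x_i^*)$ stay at distance at least $5\eta t>L$ from $Z$. By (W4), the configurations of $\phi(x_0)$ and $\phi(x_N)$ agree on $Z$, and so do those of $\phi(x_0^*)$ and $\phi(x_N^*)$.

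Write $y_i=\phi(c_i,p)$ and $y_i^*=\phi(c_ik,p)$. For $i=0$ and $i=N$ we have $d(y_i,\phi x_i)\le Lt$. So (W3) gives
$$d_Z(y_0,y_N)\le 2Lt+d(hx_0,hx_N)\le4Lt+3\eta t.$$
In the same way, $d_Z(y_0^*,y_N^*)\le4Lt+5\eta t$.

Suppose that the conclusion fails. Then $\Ball(h(c_N,p),\eta t)$ is disjoint from $Z$. By Lemma \ref{LemMark}.$ii$, the configurations of $y_N$ and $y_N^*$ agree on $Z$, and $d_Z(y_N,y_N^*)\le\eta t$. On the other hand the configurations of $y_0$ and $y_0^*$ agree off $Z$. Therefore
$$9Lt\le d(y_0,y_0^*)=d_Z(y_0,y_0^*)\le8Lt+9\eta t,$$
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThBase}]
Fix a site $b$ and configurations $c,c'$. We show that $d(h(c,b),h(c',b))\le6Lt_0$. The rest of the statement follows at once from this bound and its analogue for $\psi$.

For each site $z$ choose a geodesic from $c(z)$ to $c'(z)$ in $A$. Let $\mathcal C$ be the finite set of configurations whose value at each $z$ lies on this geodesic. For $e,e'\in\mathcal C$ we have $d((e,p),(e',p))\le2d(p,b)+C'$, where $C'$ depends only on $\mathcal C$ and $b$. By \eqref{EqSublin}, there is an integer $T\ge t_0$ such that
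\begin{equation} \label{EqFar}
d(h(e,p),h(e',p))\le3\eta T\quad\text{whenever } e,e'\in\mathcal C\text{ and }d(p,b)=T.
\end{equation}
Choose a geodesic $\gamma:\{-T,\dots,T\}\to B$ with $\gamma(0)=b$, and let
$$D=\{z\in B: d(z,\gamma(-T))\le d(z,\gamma(T))\}.$$
This set contains $b$. It is connected, because it contains every geodesic from one of its points to $\gamma(-T)$. For $z\in D$ and $0\le t\le T$ we have
$$T+t-d(z,\gamma(t))\le d(z,\gamma(-T))\le d(z,\gamma(T))\le d(z,\gamma(t))+T-t.$$
Hence $d(\gamma(t),D)=t$.

Let $\mathcal C_0$ consist of the elements of $\mathcal C$ which agree with $c$ off $D$, and put
$$\theta(t)=\max_{e\in\mathcal C_0}d\big(h(e,\gamma(t)),h(c,\gamma(t))\big).$$
For each $e\in\mathcal C_0$, some path from $(c,b)$ to $(e,b)$ has its cursor in $D$ and its configurations in $\mathcal C_0$. By Lemma \ref{LemImprove}, if $t_0\le t\le T$ and $\theta(t)\le3\eta t$, then $\theta(t)\le2\eta t$. In that case
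$$\theta(t-1)\le\theta(t)+2L\le2\eta t+2L\le3\eta(t-1).$$
As $\theta(T)\le3\eta T$ by \eqref{EqFar}, a descending induction gives $\theta(t_0)\le2\eta t_0$. Thus $\theta(0)\le2\eta t_0+2Lt_0\le3Lt_0$.

Let $c''$ be equal to $c'$ on $D$ and to $c$ off $D$. We have shown that $h(c'',b)$ is within $3Lt_0$ of $h(c,b)$. The configurations $c'$ and $c''$ differ only on $B\setminus D$, which is contained in the set defined like $D$ with $\gamma$ reversed. So the same argument shows that $h(c'',b)$ is within $3Lt_0$ of $h(c',b)$.
\end{proof}

Let $\Phi(c,b)$ denote the configuration of $\phi(c,b)$. Combining Theorem \ref{ThBase} with (W2) and (W4), and increasing $R$ by $L$, we obtain:

\begin{corollary} \label{CorLocal}
Let $D\subset B$ be connected and let $b,b'\in D$. If $c$ and $c'$ agree off $D$, then $\Phi(c,b)$ and $\Phi(c',b')$ agree off $\bphi(D)^{+R}$.
\end{corollary}

\section{Classification up to quasi-isometry} \label{SecClass}

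This section contains the proofs of Theorems \ref{ThmB} and \ref{ThmC}. We keep the notation of Section \ref{SecBase}.

\subsection{Types of quasi-isometries}
The two lemmas below are known in substance \cite{Why99,Dyu00,GT24}. We include the short proofs.

\begin{lemma} \label{LemType}
Let $f:B\to B'$ be a quasi-isometry with quasi-inverse $g$, and let $r,s\ge1$.
\begin{itemize}
\item[$(i)$] If there is $R$ such that $r|S|\le s|f(S)^{+R}|$ and $s|S'|\le r|g(S')^{+R}|$ for all finite sets $S\subset B$ and $S'\subset B'$, then $f$ has type $(r,s)$.
\item[$(ii)$] If $B$ is not amenable, then $f$ has type $(r,s)$.
\item[$(iii)$] If $B$ is amenable and $f$ has type $(r,s)$, then $f$ determines $r/s$.
\end{itemize}
\end{lemma}

\begin{proof}
$(i)$ Join $(b,i)\in B\times[r]$ to $(b',j)\in B'\times[s]$ when $d(f(b),b')\le R'$. For large $R'$, this locally finite bipartite graph satisfies Hall's condition on both sides. So it has a perfect matching.

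$(ii)$ In a non-amenable group, $|S^{+R}|\ge(1+\delta)^R|S|$ for some fixed $\delta>0$. As $f$ and $g$ have fibres of bounded size, $(i)$ applies.

$(iii)$ For finite $S'\subset B'$, the difference $r|f^{-1}(S')|-s|S'|$ is bounded in absolute value by a constant times the size of the boundary of $S'$. Apply this to F{\o}lner sets.
\end{proof}

\begin{lemma} \label{LemBuild}
Let $E_1,\dots,E_J$ be finitely generated groups. Assume that $A$ and $A'$ are bi-Lipschitz equivalent to $\prod E_i^{r_i}$ and $\prod E_i^{s_i}$ respectively. If some quasi-isometry $f:B\to B'$ has type $(r_i,s_i)$ for every $i$, then $W$ and $W'$ are quasi-isometric.
\end{lemma}

\begin{proof}
We may assume that the equivalences preserve the identity elements. A configuration of $W$ then amounts to finitely supported maps $B\times[r_i]\to E_i$, one for each $i$. The bijections $B\times[r_i]\to B'\times[s_i]$ transport it to a configuration $\alpha(c)$ of $W'$. Let $g$ be a quasi-inverse of $f$. The maps $(c,b)\mapsto(\alpha(c),f(b))$ and $(c',b')\mapsto(\alpha^{-1}(c'),g(b'))$ send adjacent vertices to vertices at bounded distance, and they are quasi-inverse to each other.
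\end{proof}

\subsection{Infinite lamps}

\begin{proposition} \label{PropLamps}
For every finite set $S\subset B$, the group $A^S$ embeds quasi-isometrically into $A'^{S'}$, where $S'=\bphi(S)^{+R}$.
\end{proposition}

\begin{proof}
Let $c_1,c_2$ be supported in $S$. In this proof the error terms may depend on $S$. There is a path from $(c_1,1)$ to $(c_2,1)$ made of $O(1)$ cursor moves and $d_{A^S}(c_1,c_2)$ lamp moves at sites of $S$. The images of these lamp moves only affect lamps in $S'$. So $\Phi(c_1,1)$ and $\Phi(c_2,1)$ differ only in a fixed finite set, and by $O(1)$ outside $S'$. It follows that
$$d(\phi(c_1,1),\phi(c_2,1))=d_{A'^{S'}}\big(\Phi(c_1,1)|_{S'},\Phi(c_2,1)|_{S'}\big)+O(1).$$
As $d((c_1,1),(c_2,1))=d_{A^S}(c_1,c_2)+O(1)$, the map $c\mapsto\Phi(c,1)|_{S'}$ is a quasi-isometric embedding.
\end{proof}

\begin{theorem} \label{ThAbelian}
Let $d\ge1$. The groups $A\wr B$ and $\Z^d\wr B'$ are quasi-isometric if and only if $A$ is virtually $\Z^e$ with $e\ge1$ and some quasi-isometry $B\to B'$ has type $(e,d)$.
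\end{theorem}

\begin{proof}
Assume that they are quasi-isometric. Neither is exceptional, by Proposition \ref{PropSublin}. By Proposition \ref{PropLamps}, applied in both directions, $A$ is infinite and embeds quasi-isometrically into a Euclidean space. So $A$ is virtually nilpotent \cite{Gro81}. A nilpotent group with such an embedding is virtually abelian \cite{Pan89,Pau01}. Hence $A$ is virtually $\Z^e$ with $e\ge1$. Comparing degrees of growth in Proposition \ref{PropLamps}, we get $e|S|\le d|\bphi(S)^{+R}|$, and symmetrically for $\bpsi$. By Lemma \ref{LemType}, $\bphi$ has type $(e,d)$.

Conversely, a group which is virtually $\Z^e$ is bi-Lipschitz equivalent to $\Z^e\times[j]$ for some $j$, hence to $\Z^e$. So Lemma \ref{LemBuild} applies.
\end{proof}

\subsection{Finite lamps}

\begin{theorem} \label{ThFinite}
Let $A$ and $A'$ be finite, of orders $m$ and $n$. If $B$ is not amenable, then $W$ and $W'$ are quasi-isometric if and only if $B$ and $B'$ are and $m,n$ have the same prime divisors. If $B$ is amenable, they are quasi-isometric if and only if $m=q^r$, $n=q^s$ and some quasi-isometry $B\to B'$ has type $(r,s)$.
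\end{theorem}

We treat one-ended and infinitely-ended bases separately. In the next proposition the lamp groups are arbitrary.

\begin{proposition} \label{PropOneEnd}
If $B$ is one-ended, then $\phi$ is at bounded distance from $(c,b)\mapsto(\alpha(c),\bphi(b))$ for some bijection $\alpha$. There is a constant $R'$ such that changing $c$ on a set $S$ changes $\alpha(c)$ only on $\bphi(S)^{+R'}$, and symmetrically for $\alpha^{-1}$.
\end{proposition}

\begin{proof}
Choose $R_1$ so that $d(\bphi(b),z')\le R$ implies $b\in\Ball(\bpsi z',R_1)$. As $B$ is one-ended, there is $R_2$ such that, for every site $z$, the complement of $\Ball(z,R_2)$ lies in a single component of the complement of $\Ball(z,R_1)$. By Corollary \ref{CorLocal}, as long as $b\notin\Ball(\bpsi z',R_2)$, the value $\Phi(c,b)(z')$ depends neither on $b$ nor on the values of $c$ outside this ball. We call it $\alpha(c)(z')$. This gives the assertion on changes of $c$.

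For an arbitrary $b$, the configurations $\alpha(c)$ and $\Phi(c,b)$ can differ only at sites $z'$ with $d(\bpsi z',b)\le R_2$. These sites are at bounded distance from $\bphi(b)$. At each of them the two values are within $L(2R_2+1)$, since the cursor can leave $\Ball(\bpsi z',R_2)$ in $2R_2+1$ steps. So $\phi(c,b)$ is at bounded distance from $(\alpha(c),\bphi(b))$.

The group $B'$ is one-ended too, so $\psi$ yields a similar map $\alpha'$. Then $(\alpha'\alpha(c),b)$ is at bounded distance from $(c,b)$ for every $b$. Letting $b$ tend to infinity, we get $\alpha'\alpha(c)=c$. Likewise $\alpha\alpha'$ is the identity.
\end{proof}

When $B$ has infinitely many ends we do not have such a bijection, and we look instead for a part of $B$ on which $\phi$ has constant multiplicity. The idea is close to Cooper's study of bi-Lipschitz maps of Cantor sets in the appendix of \cite{FM98}.

\begin{proposition} \label{PropManyEnds}
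If $A,A'$ are finite, of orders $m,n$, and $B$ has infinitely many ends, then every prime divisor of $m$ divides $n$.
\end{proposition}

\begin{proof}
Let $o=1\in B$, $o'=\bphi(o)$ and $\Phi(c)=\Phi(c,o)$. By Theorem \ref{ThBase}, we may increase $R\ge L$ so that Corollary \ref{CorLocal} holds for $\phi$ and $\psi$, that $\bphi(B)^{+R}=B'$, and that every point $(c',o')$ is within $R$ of some $\phi(c,o)$.

For a finite set $P'\supset\Ball(o',R)$, let $N(P',c')$ be the number of configurations $c$ such that $\Phi(c)$ agrees with $c'$ off $P'$. When $P'=\Ball(o',R)$ this number lies between $1$ and some constant $K$, because the lamp groups are finite. For a general $P'$ it is a sum of $n^{|P'\setminus\Ball(o',R)|}$ such numbers. Hence
\begin{equation} \label{EqRatio}
0<N(P',c'_1)\le K\,N(P',c'_2)<\infty\quad\text{for all }c'_1,c'_2.
\end{equation}

\emph{Branches.}
Fix $\rho$ so that the complement of any ball of radius $\rho$ in $B$ has at least two infinite components. A \emph{branch} is an infinite component $T$ of some $B\setminus\Ball(v,\rho)$ with $o\notin T$. Its complement is connected. There are arbitrarily many pairwise disjoint branches. Indeed, the complement of a large ball around $o$ has arbitrarily many infinite components, and we obtain a branch inside each of them by choosing $v$ deep in it.

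For a branch $T$, set $T'=B'\setminus\bphi(B\setminus T)^{+R}$. The complement of $T'$ is connected and contains $\Ball(o',R)$. Disjoint branches give disjoint sets $T'$, since $\bphi(B)^{+R}=B'$. By Corollary \ref{CorLocal}, the restriction $\Phi(c)|_{T'}$ depends only on $c|_T$. So we get a map
$$\Phi_T:A^{(T)}\longrightarrow A'^{(T')},$$
which is onto by our choice of $R$.

Suppose that $\Phi(c_1)$ and $\Phi(c_2)$ agree on $T'$. We apply Corollary \ref{CorLocal} to $\psi$ and $B'\setminus T'$, and we recall that $\psi\phi$ moves points by at most $L$. We find that $c_1$ and $c_2$ agree off $(B\setminus T)^{+R_2}$, for a constant $R_2$ independent of $T$. This set meets $T$ only inside $\Ball(v,\rho+R_2)$. Hence the multiplicity $\nu_T(c')=|\Phi_T^{-1}(c')|$ is bounded by a constant $\nu^*$ independent of $T$.

\emph{Some branch has constant multiplicity.}
Let $T_1,\dots,T_J$ be disjoint branches. For each $j$ choose a connected set $D_j\supset T_j\cup\{o\}$ with $D_j\setminus T_j$ finite. Only finitely many sites of $D_j$ lie within a given distance of $B\setminus T_j$, so $\bphi(D_j)^{+R}\setminus T'_j$ is finite. Thus
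$$P'=\bigcup_j\bphi(D_j)^{+R}\setminus\bigcup_jT'_j$$
is a finite set containing $\Ball(o',R)$. Its complement is the disjoint union of the sets $T'_j$ and of a set $Q'$ which meets no $\bphi(D_j)^{+R}$. By Corollary \ref{CorLocal}, $\Phi(c)|_{Q'}$ depends only on the values of $c$ off $\bigcup T_j$. So the conditions defining $N(P',c')$ bear on disjoint sets of sites, and
$$N(P',c')=N_0(c'|_{Q'})\prod_{j=1}^J\nu_{T_j}(c'|_{T'_j})$$
for some function $N_0$. If no $\nu_{T_j}$ is constant, then \eqref{EqRatio} gives $(1+1/\nu^*)^J\le K$. This fails for large $J$.

\emph{Conclusion.}
Let $T$ be a branch with constant multiplicity $\nu$, and let $S\subset T$ be finite. Choose a finite connected set $D\supset S\cup\{o\}$ and put $S'=T'\cap\bphi(D)^{+R}$. The preimage under $\Phi_T$ of the set of configurations supported in $S'$ has $\nu n^{|S'|}$ elements. By Corollary \ref{CorLocal}, it is invariant under all changes on $S$. Hence $m^{|S|}$ divides $\nu n^{|S'|}$. As $\nu$ is fixed and $|S|$ is arbitrary, the result follows.
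\end{proof}

\begin{proof}[Proof of Theorem \ref{ThFinite}]
Let $v_p$ denote the $p$-adic valuation. Any bijection between finite groups is bi-Lipschitz. So the conditions are sufficient by Lemma \ref{LemBuild}. In the amenable case we use the single group $\Z/q\Z$. In the non-amenable case we use the groups $\Z/p\Z$ with exponents $v_p(m),v_p(n)$, together with Lemma \ref{LemType}.$ii$.

Conversely, assume that $W$ and $W'$ are quasi-isometric. If $B$ is two-ended, so is $B'$ by Proposition \ref{PropSublin}. Then $W$ and $W'$ have finite-index subgroups $A^j\wr\Z$ and $A'^{j'}\wr\Z$. By \cite{EFW13}, two lamplighter groups over $\Z$ are quasi-isometric only if the orders of their lamp groups are powers of a common integer. So $m$ and $n$ are powers of a common integer. All types occur, because $B\times[r]$ and $B'\times[s]$ are bi-Lipschitz equivalent to $\Z$.

In the remaining cases Theorem \ref{ThBase} shows that $B$ and $B'$ are quasi-isometric. If they have infinitely many ends, they are not amenable, and we apply Proposition \ref{PropManyEnds} in both directions.

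If they are one-ended, we use Proposition \ref{PropOneEnd} and count as in \cite{GT24}. Let $S\subset B$ be finite and let $S'=\bphi(S)^{+R'}$. The preimage under $\alpha$ of the set of configurations supported in $S'$ has $n^{|S'|}$ elements and is invariant under changes on $S$. Therefore
$$v_p(m)\,|S|\le v_p(n)\,|\bphi(S)^{+R'}|$$
for every prime $p$, and symmetrically. So $m$ and $n$ have the same prime divisors, and $\bphi$ has type $(v_p(m),v_p(n))$ for each of them. If $B$ is amenable, the ratio $v_p(m)/v_p(n)$ does not depend on $p$, by Lemma \ref{LemType}.$iii$. Write it as $r/s$ in lowest terms. Then $m=q^r$ and $n=q^s$ for some integer $q$, and $\bphi$ has type $(r,s)$ by Lemma \ref{LemType}.$i$.
\end{proof}

\section{Groups quasi-isometric to $\Z\wr\Z$} \label{SecRigid}

In this section $W=\Z\wr\Z$, and $q:\Gamma\to W$ is a quasi-isometry from a finitely generated group, with quasi-inverse $\bar q$. A \emph{box of rank $j$} is a component of $\pi^{-1}(I)$, where $I\subset\Z$ is an interval with $j$ elements. It is quasi-isometric to $\Z^j$ and isometrically embedded in $W$.

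\begin{theorem} \label{ThRigid}
The group $\Gamma$ has a subgroup $\Gamma_0=N\rtimes\Z$ of index at most two such that $N$ is locally virtually abelian. If $\Gamma$ has unique roots, then $\Gamma_0$ is isomorphic to a finite-index subgroup of $W$.
\end{theorem}

\begin{lemma} \label{LemChi}
There are a subgroup $\Gamma_0$ of index at most two and a homomorphism $\chi:\Gamma_0\to\R$ at bounded distance from $\pi\circ q$.
\end{lemma}

\begin{proof}
For $g\in\Gamma$, the maps $\phi_g:x\mapsto q(g\bar q(x))$ are quasi-isometries of $W$ with uniform constants. All the bounds below are uniform in $g$. By Theorem \ref{ThBase}, $\phi_g$ covers a quasi-isometry $\bphi_g$ of $\Z$. The latter sends an interval $[i,j]$ into a bounded neighbourhood of the interval between $\bphi_g(i)$ and $\bphi_g(j)$. So Proposition \ref{PropLamps} gives $|i-j|\le|\bphi_g(i)-\bphi_g(j)|+O(1)$. The reverse inequality comes from $g^{-1}$. Hence $\bphi_g$ is at bounded distance from an isometry.

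Let $\Gamma_0$ be the subgroup on which these isometries are translations. For $g,x\in\Gamma_0$ we have $\pi q(gx)=\pi q(g)+\pi q(x)+O(1)$, that is, $\pi\circ q$ is a quasimorphism on $\Gamma_0$. As $W$ is amenable, so is $\Gamma_0$. Every quasimorphism on an amenable group is at bounded distance from a homomorphism.
\end{proof}

From now on we work in $\Gamma_0$, we take $\bar q$ with values in $\Gamma_0$, and we set $N=\ker\chi$. For any finite generating set of $\Gamma_0$, Lemma \ref{LemChi} provides a constant $R$ with the following property.
\begin{itemize}
\item[(T)] For every interval $I\subset\R$, the image under $q$ of a path in $\chi^{-1}(I)$ can be interpolated to a path in $\pi^{-1}(I^{+R})$ which is at most $R$ times longer. The same holds for $\bar q$, with $\chi$ and $\pi$ exchanged.
\end{itemize}
In particular, when $I$ is bounded, the components of $\chi^{-1}(I)$ have polynomial growth for their path metric.

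\begin{lemma} \label{LemCyclic}
The image of $\chi$ is infinite cyclic.
\end{lemma}

\begin{proof}
We use a valuation in the spirit of \cite{Bro87}. Let $\ell(x,y)$ be the infimum of the numbers $j$ such that $x$ and $y$ are joined by a path in $\{\chi\le j\}$. Then
$$\ell(x,z)\le\max(\ell(x,y),\ell(y,z)),\qquad\ell(gx,gy)=\ell(x,y)+\chi(g).$$
For $a\in N$ we write $\ell(a)=\ell(1,a)$, so that $\ell(aa')\le\max(\ell(a),\ell(a'))$ and $\ell(a^{-1})=\ell(a)$. Let $\mu$ be the maximum of $|\chi|$ on the generators.

We claim that $\ell$ is unbounded on $N$. Change the lamp of $q(1)$ at a large site $j$, and let $w$ be the image of the resulting point under $\bar q$. Then $\chi(w)$ is bounded independently of $j$, while $\ell(1,w)\ge j-R$ by (T) and (W1). We can reorder the letters of a word for $w$ so that $|\chi|\le\mu+|\chi(w)|$ on all its prefixes. Let $w'$ be the element obtained. Then $a=ww'^{-1}$ belongs to $N$ and $\ell(a,w)\le\mu+|\chi(w)|$. So $\ell(a)\ge j-R$ for large $j$, as claimed. Fix $a\in N$ with $\ell(a)>2\mu$.

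The homomorphism $\chi$ is unbounded. If its image is not cyclic, there are generators $s,s'$ with $\chi(s)>0>\chi(s')$ and $\chi(s)/\chi(s')$ irrational. Define $g_0=1$, then $g_{i+1}=g_is$ if $\chi(g_i)\le0$ and $g_{i+1}=g_is'$ otherwise. The numbers $\chi(g_i)$ are distinct and lie in $[-\mu,\mu]$. Let $a_i=g_iag_i^{-1}$. We have $\ell(1,g_i)\le\mu$ and $\ell(a_i,g_ia)\le\mu$, whereas $\ell(g_i,g_ia)=\ell(a)+\chi(g_i)>\mu$. Hence the numbers $\ell(a_i)=\ell(a)+\chi(g_i)$ are distinct and positive.

List $a_1,\dots,a_M$ in decreasing order of $\ell$. The $2^M$ products of subsequences of this list are distinct. Indeed, after cancelling a common prefix, an equality would express some $a_i$ by elements with smaller values of $\ell$. Each product is joined to $1$ by a path of length at most $M(2M+|a|)$ along which $|\chi|\le\mu(1+|a|)$. This contradicts polynomial growth.
\end{proof}

Thus $\Gamma_0=N\rtimes\langle t\rangle$ with $\chi(t)=\lambda>0$. We generate $\Gamma_0$ by $t$ and a finite set $S\subset N$. For an interval $I\subset\Z$, let $N_I$ be the subgroup generated by the sets $t^iSt^{-i}$ with $i\in I$. Every finitely generated subgroup of $N$ is conjugate into some $N_{[0,j]}$.

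\begin{lemma} \label{LemRank}
There are constants $C$ and $j_0$ such that:
\begin{itemize}
\item[$(i)$] each $N_{[0,j]}$ is virtually nilpotent, with degree of growth at most $\lambda j+C$ and Hirsch length at least $\lambda j-C$;
\item[$(ii)$] $N_{(-\infty,0]}\cap N_{[j_0,\infty)}$ is finite.
\end{itemize}
\end{lemma}

\begin{proof}
$(i)$ Up to conjugation we replace $[0,j]$ by a translate $I=[i_1,i_2]$ which is centred at $0$ up to $1/2$. The component $\Omega$ of $1$ in $\chi^{-1}([\lambda i_1,\lambda i_2])$ is $\bigcup_{i\in I}N_It^i$. With its path metric it is quasi-isometric to $N_I$. By (T), $q$ is a Lipschitz map with fibres of bounded size from $\Omega$ into a box of rank at most $\lambda j+C$. This bounds the growth, so $N_I$ is virtually nilpotent \cite{Gro81}. For large $j$, the map $\bar q$ embeds a box of rank at least $\lambda j-C$ quasi-isometrically into $\Omega$. This bounds from below the asymptotic dimension of $N_I$, which is equal to its Hirsch length \cite{DS06}.

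$(ii)$ Take $j_0$ with $\lambda j_0>2R$. Let $g$ lie in the intersection, and let $Z$ be the set of sites not exceeding $R$. There is a path from $1$ to $g$ in $\{\chi\le0\}$, so the configurations of $q(1)$ and $q(g)$ agree off $Z$. There is a path from $t^{j_0}$ to $gt^{j_0}$ in $\{\chi\ge\lambda j_0\}$, so the configurations of $q(t^{j_0})$ and $q(gt^{j_0})$ agree on $Z$. The cursors of these last two points are within $2R$ of each other. By (W3) we get $d(q(1),q(g))\le2Rj_0+2R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThRigid}]
Let $H_j$ be a torsion-free nilpotent subgroup of finite index in $N_{[0,j]}$. By the Bass--Guivarc'h formula \cite{DK18}, the degree of growth of $H_j$ is at least the sum of the Hirsch lengths of $H_j$ and $[H_j,H_j]$. So, by Lemma \ref{LemRank}.$i$, the Hirsch length of $[H_j,H_j]$ is at most $2C$ for every $j$.

Suppose that some $[H_j,H_j]$ contains an element $z\neq1$. Put $P=j+j_0$, fix an integer $M>2C$ and let $J=MP$. In a finitely generated nilpotent group, the derived subgroup of a finite-index subgroup has finite index in the derived subgroup. So, after replacing $z$ by a power, the elements $z_i=t^{iP}zt^{-iP}$ with $0\le i<M$ all belong to $[H_J,H_J]$. By Lemma \ref{LemRank}.$ii$, no non-trivial power of $z_i$ lies in $\langle z_0,\dots,z_{i-1}\rangle$. Hence these subgroups have strictly increasing Hirsch lengths, and that of $[H_J,H_J]$ is at least $M$. This is a contradiction. So every $H_j$ is abelian, and $N$ is locally virtually abelian.

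Assume now that $\Gamma$ has unique roots. Then $N$ is torsion-free, and two elements commute as soon as non-trivial powers of them do. So $N$ is abelian, and it is a non-zero finitely generated module over $\Z[t^{\pm1}]$. Let $g\in N$ be annihilated by a non-zero polynomial. The space $\Q[t^{\pm1}]g$ is finite-dimensional, so it is spanned by the vectors $t^ig$ with $i\ge i_0$, and also by those with $i\le -i_0$, for any $i_0$. A non-zero multiple of $g$ therefore lies in the finite group of Lemma \ref{LemRank}.$ii$, and $g$ is trivial.

Thus $N$ is a torsion-free module, and it embeds into its double dual $N^{**}$. The ring $\Z[t^{\pm1}]$ is regular of dimension two, with finite residue fields at its maximal ideals. Hence $N^{**}$ is projective, and $N^{**}/N$, which is supported in codimension two, is finite. Finitely generated projective modules over $\Z[t^{\pm1}]$ are free \cite{Swa78}. So $\Gamma_0$ has finite index in $\Z^e\wr\Z$ for some $e\ge1$, and this group has index $e$ in $\Z\wr\Z$.
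\end{proof}

\end{document}
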